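\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\def\N{\mathbb N}\def\Z{\mathbb Z}\def\Q{\mathbb Q}\def\R{\mathbb R}\def\C{\mathbb C}
\def\A{\mathcal A}\def\B{\mathcal B}\def\U{\mathcal U}\def\M{\mathcal M}\def\L{\mathcal L}
\def\h{\mathfrak h}\def\tB{\widetilde B}\def\loc{\mathrm{loc}}
\def\a{\alpha}\def\b{\beta}\def\g{\gamma}\def\e{\varepsilon}

\title{\bf Cluster algebras with no positive basis\\ and no monoidal categorification}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that the cluster algebra of a closed surface of positive genus with at least three
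punctures has no basis with nonnegative structure constants containing the cluster monomials,
for any choice of frozen variables. It therefore has no monoidal categorification, and the strong
positivity conjecture fails, already for a quiver with nine vertices.
For a suitable choice of two frozen variables, the algebra is not even a flat module over its
ring of coefficients.
\end{abstract}

\setcounter{tocdepth}{1}
{\footnotesize \tableofcontents}

\section{Introduction}

Fomin and Zelevinsky \cite{FZ} designed cluster algebras as a model for the multiplicative
properties of dual canonical bases. This led to three general conjectures: cluster monomials
are linearly independent, their Laurent expansions are positive, and they belong to a basis
with nonnegative structure constants. The last one, which implies the other two, is the
\emph{strong positivity conjecture} (see \cite{F}).

A \emph{monoidal categorification}, in the sense of Hernandez and Leclerc \cite{HL1,HL2},
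yields all three properties, since the classes of the simple objects form such a basis.
The first examples, of types $A$ and $D$, were given in \cite{HL1,HL2}. Many others have since
been obtained from quiver varieties \cite{N,KQ}, quantum affine algebras \cite{Q,KKOP},
quiver Hecke algebras \cite{KKKO} and affine Grassmannians \cite{CW}.
Every skew-symmetric cluster algebra has an additive categorification by a quiver with
potential, and one may ask whether it also has a monoidal one.

The first two conjectures are now theorems \cite{CKLP,LS,GHKK}. Towards the third, Gross,
Hacking, Keel and Kontsevich \cite{GHKK} constructed a positive basis of an algebra lying between
the cluster algebra $\A$ and the upper cluster algebra $\U$, and Davison and Mandel \cite{DM}
obtained a quantum version. For exchange matrices of full rank, this proves strong
positivity when $\A=\U$. To our knowledge, the conjecture for $\A$ itself has remained open.

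In this note we disprove it. Let $\A$ be a cluster algebra, with arbitrary frozen variables,
attached to a closed surface of genus $g\ge1$ with $m\ge3$ punctures. We show that $\A$ has no
positive basis containing the cluster monomials, and hence no monoidal categorification
(Theorem~\ref{TH1}). The same holds for its quantizations. We also choose frozen variables for which
$\A$ is not flat over its ring of coefficients, so that it has no basis of any kind over this ring
(Theorem~\ref{TH2}). These algebras are otherwise well behaved: they are skew-symmetric and of
finite mutation type \cite{FST}, they have maximal green sequences \cite{BM}, and their quivers
carry potentials with finite-dimensional Jacobian algebras \cite{La1}.

The obstruction comes from associativity. We find three cluster variables $u_1,u_2,u_3$ such that
$(u_1,u_2)$ and $(u_2,u_3)$ are exchange pairs. The two bracketings of $u_1u_2u_3$ split this
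product into two summands in two different ways. A positive basis would give a common refinement
into four summands. Laurent positivity determines these summands, and they do not lie in $\A$.

The closest earlier work is that of Moon and Wong \cite{MW}. They proved that $\A\ne\U$ for
closed surfaces of positive genus and trivial coefficients, by reducing modulo $2$ to the
once-punctured case studied by Ladkani \cite{La2}. Our removal of punctures in \S\ref{notin} is a
signed variant of their idea, and the use of a grading goes back to \cite{BFZ}.
The inequality $\A\neq\U$ prevents a basis of $\U$ from being a basis of $\A$, but it does not
prevent $\A$ from having a positive basis of its own.

We do not treat spheres, or closed surfaces with fewer than three punctures. Nor do we settle the
conjecture of \cite{HL1} that real simple modules over quantum affine algebras are cluster
monomials, for which see \cite{S}.

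\section{Cluster algebras and positive bases}

\subsection{}
Let $\tB=(b_{ij})$ be an $r\times n$ integer matrix whose first $n$ rows form a skew-symmetric
matrix $B$. A cluster consists of $n$ mutable variables and of the frozen variables
$x_{n+1},\dots,x_r$. The exchange relations are
\[
x_kx_k^*=\prod_{i=1}^r x_i^{[b_{ik}]_+}+\prod_{i=1}^r x_i^{[-b_{ik}]_+},
\qquad [b]_+=\max(b,0).
\]
We write $\A(\tB)$ for the ring generated by all cluster variables, including the frozen ones,
and $\A(\tB)_\loc$ for its localization at the frozen variables.
A \emph{cluster monomial} is a product of variables from one cluster.

Every element of $\A(\tB)_\loc$ is a Laurent polynomial over $\Z$ in every cluster \cite{FZ}.
Setting the frozen variables equal to $1$ defines a ring homomorphism $a\mapsto\bar a$ from
$\A(\tB)_\loc$ to the coefficient-free algebra $\A(B)$, compatible with Laurent expansions.
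When a cluster is fixed, $F\le G$ means that the expansion of $G-F$ has nonnegative coefficients.

\subsection{}
A $\Z$-basis $\B$ of a ring is \emph{positive} if the set $\N\B$ of its nonnegative integer
combinations is closed under multiplication.

\begin{definition}
A \emph{monoidal categorification} of a cluster algebra is an abelian monoidal category $\M$,
with objects of finite length and biexact tensor product, together with an isomorphism between
the cluster algebra and the Grothendieck ring of $\M$ under which every cluster monomial is the
class of a simple object.
\end{definition}

The definition in \cite{HL2} also asks that every real simple object give a cluster monomial.
Our negative result applies a fortiori to that definition. In both cases, the classes of the simple
objects form a positive basis containing the cluster monomials.

We shall need two properties of such bases. The first is the argument of
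\cite[Proposition 2.2]{HL1}, and the second is the Riesz refinement property.

\begin{lemma}\label{refine}
Let $\B$ be a positive basis of $\A(\tB)$ or of $\A(\tB)_\loc$ containing all the monomials in a
cluster $\mathbf x$.
\begin{itemize}
\item[\rm(i)] Every element of $\N\B$ has a nonnegative Laurent expansion in $\mathbf x$.
\item[\rm(ii)] If $P^\pm,R^\pm\in\N\B$ satisfy $P^++P^-=R^++R^-$, there exist
$Q^{st}\in\N\B$ $(s,t\in\{+,-\})$ such that
\[
P^s=Q^{s+}+Q^{s-},\qquad R^t=Q^{+t}+Q^{-t}.
\]
\end{itemize}
\end{lemma}

\begin{proof}
(i) Given $b\in\N\B$, choose a monomial $M$ in $\mathbf x$ such that $Mb$ is a polynomial in
$\mathbf x$. Then $Mb\in\N\B$, and its expansion in monomials is its expansion in $\B$.

(ii) Working one coordinate at a time, we may assume that $P^\pm,R^\pm\in\N$.
Put $Q^{++}=\min(P^+,R^+)$, $Q^{+-}=P^+-Q^{++}$, $Q^{-+}=R^+-Q^{++}$ and $Q^{--}=\min(P^-,R^-)$.
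\end{proof}

\section{Cluster algebras of closed surfaces}

All the facts recalled in \S\ref{tagged} and \S\ref{lambda} are taken from \cite{FST,FT}.

\subsection{}\label{tagged}
From now on, $\Sigma$ is a closed connected oriented surface of genus $g\ge1$ with $m\ge3$
punctures. An ideal triangulation of $\Sigma$ has $n=6g-6+3m$ arcs and $4g-4+2m$ triangles.
A \emph{tagged arc} is an arc which does not bound a once-punctured monogon, and each of whose
ends is marked plain or notched. \emph{The two ends of a loop must carry the same tag.}
Ends are plain unless otherwise stated. We write $\g^{(p)}$ for the tagged arc obtained from $\g$
by changing all its tags at the puncture~$p$.

An ideal triangulation defines a tagged triangulation: a loop $\ell$ which bounds a self-folded
triangle, with inner puncture $p$ and inner arc $\b$, is replaced by $\b^{(p)}$.
Every tagged triangulation has an exchange matrix. We say that $\tB$ is \emph{of type} $\Sigma$ if
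$B$ is one of these matrices. In this case the mutable variables $x_\g$ of $\A(\tB)$ are labeled by
all the tagged arcs, the seeds by all the tagged triangulations, and mutations correspond to flips.

Suppose that two tagged arcs $\g^+,\g^-$ bound a digon containing a single puncture $p$.
Let $\b,\b'$ join $p$ to the two corners, with the same tags at the corners as $\g^\pm$.
Then $\g^+,\g^-,\b,\b^{(p)}$ belong to a tagged triangulation in which $\b$ and $\b^{(p)}$ are
the only arcs ending at $p$. These two arcs have equal rows and equal columns in $B$, and their
exchange relations are
\begin{equation}\label{digon}
x_\b\,x_{\b'^{(p)}}=M_+x_{\g^+}+M_-x_{\g^-},\qquad
x_{\b^{(p)}}\,x_{\b'}=M'_+x_{\g^+}+M'_-x_{\g^-},
\end{equation}
where $M_\pm,M'_\pm$ are monomials in the frozen variables.

\subsection{}\label{lambda}
Let $\A=\A(B)$ be the coefficient-free cluster algebra of type $\Sigma$. In $\A$ we simply write
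$\g$ for $x_\g$. For a loop $\ell$ as above we put $\ell=\b\,\b^{(p)}$.
These elements are Penner's lambda lengths \cite{P}. In particular, the diagonals $X,X'$ of a
quadrilateral with consecutive sides $a,b,c,d$ satisfy the Ptolemy relation $XX'=ac+bd$.

The length of the horocycle at a puncture $p$ is an element $h_p$ of the fraction field of $\A$.
In every ideal triangulation it is given by
\begin{equation}\label{horo}
h_p=\sum\frac{a}{bc},
\end{equation}
where the sum runs over all corners of triangles at $p$, the sides adjacent to the corner being
$b,c$ and the opposite side being $a$. If a tagged arc $\g$ has $k$ plain ends at $p$, then
\begin{equation}\label{notch}
\g^{(p)}=h_p^{\,k}\,\g .
\end{equation}
Thus, without coefficients, both relations (\ref{digon}) become
\begin{equation}\label{digon0}
h_p\,\b\,\b'=\g^++\g^-.
\end{equation}

\subsection{}\label{grading}
Let $\deg_p\g$ be the number of plain ends of $\g$ at $p$ minus the number of notched ends at $p$.
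The Ptolemy relations are homogeneous for the number of ends at $p$. By (\ref{horo}), $h_p$ then
has degree $-2$ at $p$ and degree $0$ at the other punctures. So, by (\ref{notch}), the $\deg_p$
define a $\Z^m$-grading of $\A$. Equivalently, in every seed,
\begin{equation}\label{balanced}
\sum_{i=1}^n(\deg_pi)\,b_{ik}=0\qquad(1\le k\le n).
\end{equation}
Hence they also define a grading of every $\A(\tB)$ of type $\Sigma$, with the frozen variables in
degree~$0$.

\begin{lemma}\label{square}
Let $\L$ be the ring of Laurent polynomials in the arcs of an ideal triangulation without
self-folded triangles, and let $\h\subset\L$ be the ideal generated by all the $h_p$.
Then every element of $\A$ of degree $0$ lies in $\Z+\h^2$.
\end{lemma}

\begin{proof}
It is enough to consider a product of $k\ge1$ tagged arcs which has degree $0$. Exactly $k$ of its
$2k$ ends are notched. Since plain arcs belong to $\L$, the product lies in $\h^k$ by
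(\ref{notch}). Moreover $k\neq1$, for a single arc of degree $0$ would be a loop with two
different tags.
\end{proof}

\subsection{}\label{config}
Choose a nonseparating simple closed curve on $\Sigma$ which passes through exactly three
punctures $p_1,p_2,p_3$. They cut it into three arcs $\b_{12},\b_{23},\b_{31}$, where $\b_{ij}$
joins $p_i$ to $p_j$. Call $+$ and $-$ the two sides of the curve. For $s,t\in\{+,-\}$, define the
following arcs running along it.
\[
\begin{array}{|c|c|l|}
\hline
\g^s&\text{from $p_1$ to $p_3$}&\text{passes $p_2$ on side $s$}\\
\eta^t&\text{from $p_2$ to $p_1$}&\text{passes $p_3$ on side $t$}\\
\a^{st}&\text{from $p_1$ to $p_1$}&\text{passes $p_2$ on side $s$, then $p_3$ on side $t$}\\
\hline
\end{array}
\]
We abbreviate $h_{p_i}$ to $h_i$ and $\g^{(p_i)}$ to $\g^{(i)}$.
The loops $\a^{s+},\a^{s-}$ bound a digon around $p_3$, and the loops $\a^{+t},\a^{-t}$ bound a
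digon around $p_2$. So (\ref{digon0}) gives
\begin{equation}\label{four}
h_3\,\g^s\b_{31}=\a^{s+}+\a^{s-},\qquad h_2\,\b_{12}\,\eta^t=\a^{+t}+\a^{-t}.
\end{equation}
The key element is
\[
w=h_1\,\a^{++}.
\]
It has degree $0$, and may be thought of as the loop $\a^{++}$ notched at only one of its ends.
The argument has three steps.

\smallskip
(1) We show that $w\notin\A$, using Lemma~\ref{square}.

(2) We compare the Laurent expansions of the four elements $h_1\a^{st}$ in a well-chosen cluster.

(3) We apply Lemma~\ref{refine} to a product of three cluster variables. By (2), one term of
the refinement specializes to $w$, which contradicts (1).

\smallskip\noindent
The torus with three punctures needs a small correction, given in Example~\ref{torus} and
Lemma~\ref{notin2}.

\section{Nonexistence of positive bases}

We write
\[
A_+=\a^{++},\qquad A_-=\a^{--},\qquad X=\a^{+-},\qquad X'=\a^{-+}.
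\]

\subsection{}\label{notin}
The loop $A_+$ is nonseparating. So it belongs to a triangulation $T^1$ of $\Sigma$ whose only
vertex is $p_1$ and whose arcs avoid the other punctures. We insert these punctures one at a time:
$T^{k+1}$ is obtained from $T^k$ by joining a new puncture to the three corners of the triangle
containing it. We draw the new arcs so that every puncture not yet inserted lies in a triangle
with a corner at $p_1$. In each $T^k$ the three sides of any triangle are distinct, and $T^m$ is
an ideal triangulation. Let $\L$ and $\h$ be attached to $T^m$ as in Lemma~\ref{square}.

Give a triangle $\Delta$ of $T^k$ the sign $\e(\Delta)=(-1)^j$, where $j$ is the number of
punctures in its interior. For a vertex $p$ of $T^k$, let $h_p^{[k]}$ be the sum (\ref{horo}) for
$T^k$, with each term multiplied by the sign of its triangle. Thus $h_p^{[m]}=h_p$, and
\begin{equation}\label{base}
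h_1^{[1]}=\sum_{\Delta}\e(\Delta)\Bigl(\frac a{bc}+\frac b{ca}+\frac c{ab}\Bigr),
\end{equation}
where $\Delta$ runs over the triangles of $T^1$ and $a,b,c$ are its sides.

Suppose that $T^{k+1}$ is obtained by inserting $p$ in a triangle $\Delta$ with sides $a,b,c$.
Let $r_a$ be the new arc ending at the corner opposite to $a$, and let $\e_a$ be the sign of the
new triangle with side $a$. Define $r_b,r_c,\e_b,\e_c$ in the same way, and put
\[
N=\e_aar_a+\e_bbr_b+\e_ccr_c .
\]
Then $h_p^{[k+1]}=N/(r_ar_br_c)$. Since $\e(\Delta)=-\e_a\e_b\e_c$, the two new corners at the
outer end of $r_a$ contribute
\begin{equation}\label{corner}
\frac{\e_br_c}{b\,r_a}+\frac{\e_cr_b}{c\,r_a}
=\e(\Delta)\frac a{bc}+\frac{\e_b\e_cN}{bc\,r_a},
\end{equation}
and similarly for $r_b$ and $r_c$. Consequently,
\begin{equation}\label{forget}
N=0\quad\Longrightarrow\quad h_p^{[k+1]}=0\ \text{ and }\
h_{p'}^{[k+1]}=h_{p'}^{[k]}\ \text{ for every vertex $p'$ of $T^k$.}
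\end{equation}

\begin{proposition}\label{notin1}
The element $w$ does not belong to $\A$.
\end{proposition}

\begin{proof}
We construct a point $\xi$ of the torus $(\C^*)^{T^m}$ at which all the $h_p$ vanish and
$dh_1\ne0$.

A monomial $a/(bc)$ determines the set $\{a,b,c\}$. So the three monomials attached to a triangle
have the same total coefficient in (\ref{base}). Hence $h_1^{[1]}$ is either zero or has at least
three terms, and it vanishes at some point of $(\C^*)^{T^1}$. Extend this point by choosing, at
each insertion, nonzero values of $r_a,r_b,r_c$ such that $N=0$. By (\ref{forget}), all the $h_p$
vanish at the resulting point $\xi$.

At the last insertion we have $\e_a=\e_b=\e_c=1$, and (\ref{corner}) gives
\[
h_1=h_1^{[m-1]}+N\sigma .
\]
Here $\sigma$ is the sum of those of the terms $1/(bcr_a)$, $1/(car_b)$, $1/(abr_c)$ whose corner
is at $p_1$. There is at least one such term, say the first. Take $r_b=1$ and
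$r_c=-(ar_a+b)/c$, with $r_a\neq0$ small. Then $N=0$ and $\sigma\ne0$, so
$\partial h_1/\partial r_a=a\sigma\neq0$ at $\xi$.

Every element of $\Z+\h^2$ has zero differential at $\xi$. On the other hand $A_+$ is one of the
coordinates of the torus, so $dw=A_+\,dh_1\ne0$ at $\xi$. We conclude by Lemma~\ref{square}.
\end{proof}

\subsection{}\label{seed}
We now use another ideal triangulation $T$. The loops $A_+$ and $A_-$ bound a digon $D$ containing
$p_2$ and $p_3$. Inside $D$, let $\ell_2$ and $\ell_3$ be the loops bounding the self-folded
triangles with inner arcs $\b_{12}$ and $\b_{31}$. The rest of $D$ is a quadrilateral with
consecutive sides $A_+,\ell_3,A_-,\ell_2$ and with diagonals $X,X'$. Therefore
\[
XX'=A_+A_-+\ell_2\ell_3 .
\]
Let $T$ consist of $A_\pm,X,\ell_2,\ell_3,\b_{12},\b_{31}$ and of a triangulation of the complement
of $D$ without self-folded triangles. This complement is connected, and it contains $4g+2m-8$
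triangles.

Let $\mathbf x$ be the cluster of $T$. Since $\ell_2=\b_{12}\b_{12}^{(2)}$ and
$\ell_3=\b_{31}\b_{31}^{(3)}$, the Laurent monomials in $\mathbf x$ are the same as the Laurent
monomials in the arcs of $T$. Formula (\ref{horo}) reads
\begin{equation}\label{h1}
h_1=X\Bigl(\frac1{\ell_3A_+}+\frac1{\ell_2A_-}\Bigr)
+\frac1X\Bigl(\frac{\ell_3}{A_+}+\frac{A_+}{\ell_3}+\frac{\ell_2}{A_-}+\frac{A_-}{\ell_2}\Bigr)
+\frac2{\ell_2}+\frac2{\ell_3}+H,
\end{equation}
where $H$, the contribution of the triangles outside $D$, does not involve $X,\ell_2,\ell_3$.

\begin{lemma}\label{support}
Consider Laurent expansions in $\mathbf x$.
\begin{itemize}
\item[\rm(i)] The elements $h_1X$ and $h_1X'$ have no monomial in common.
\item[\rm(ii)] The common monomials of $h_1A_+$ and $h_1A_-$ are those of $HA_+$ and $HA_-$.
If $(g,m)\ne(1,3)$, there are none.
\end{itemize}
\end{lemma}

\begin{proof}
(i) The exponents of $X$ are nonnegative in $h_1X$ and nonpositive in $h_1X'$. The terms of
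exponent $0$ are, respectively,
\[
\frac{\ell_3}{A_+}+\frac{A_+}{\ell_3}+\frac{\ell_2}{A_-}+\frac{A_-}{\ell_2}
\qquad\text{and}\qquad
\frac{\ell_2}{A_+}+\frac{A_+}{\ell_2}+\frac{\ell_3}{A_-}+\frac{A_-}{\ell_3}.
\]
These eight monomials are distinct.

(ii) Suppose that $\mu A_+=\mu'A_-$ for two monomials $\mu,\mu'$ of $h_1$. Then $\mu\ne\mu'$, and
they have the same exponents in $(X,\ell_2,\ell_3)$. For the eight monomials displayed in
(\ref{h1}), these triples of exponents are nonzero and pairwise distinct. So $\mu$ and $\mu'$ both
occur in $H$.

Write $\mu=a/(bc)$ and $\mu'=a'/(b'c')$, where $\{a,b,c\}$ and $\{a',b',c'\}$ are the sides of
triangles outside $D$. Then
\[
A_+\,a\,b'c'=A_-\,a'\,b\,c .
\]
If $A_+=a'$, then $a=A_-$ because $a\notin\{b,c\}$, and so $\{b',c'\}=\{b,c\}$.
Otherwise we may assume that $A_+=b$. Then $a'=a$ because $a'\notin\{b',c'\}$, and so
$\{b',c'\}=\{A_-,c\}$. In both cases there are two triangles outside $D$ with sides
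$\{A_+,e,e'\}$ and $\{A_-,e,e'\}$, for some arcs $e,e'$. They are glued to each other along $e$
and $e'$, so they fill the connected complement of $D$. Hence $4g+2m-8=2$, that is,
$(g,m)=(1,3)$.
\end{proof}

\begin{example}\label{torus}
Let $(g,m)=(1,3)$. The complement of $D$ is an annulus made of two triangles $\{A_\pm,e,e'\}$.
The quiver of $T$ has nine vertices. Its arrows are a double arrow $e\rightrightarrows e'$ and
\[
e'\to A_\pm\to e,\qquad X\to A_\pm,\qquad
A_-\to\b_{12},\,\b_{12}^{(2)}\to X,\qquad A_+\to\b_{31},\,\b_{31}^{(3)}\to X .
\]
We have
\[
H=\frac{A_+^2+e^2+e'^2}{A_+ee'}+\frac{A_-^2+e^2+e'^2}{A_-ee'} .
\]
So the coefficientwise minimum of $h_1A_+$ and $h_1A_-$ is
\[
z=\frac{A_+A_-+e^2+e'^2}{ee'} .
\]
\end{example}

When $(g,m)\ne(1,3)$ we put $z=0$. In all cases, $z$ is the coefficientwise minimum of $h_1A_+$
and $h_1A_-$ in the cluster $\mathbf x$.

\begin{lemma}\label{notin2}
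Let $z'$ be a Laurent polynomial in $\mathbf x$ with $0\le z'\le z$. Then $w-z'\notin\A$.
\end{lemma}

\begin{proof}
By Proposition~\ref{notin1}, we may assume that $(g,m)=(1,3)$. In \S\ref{notin} we can take
$T^1=\{A_+,e,e'\}$. Both $p_2$ and $p_3$ lie in the same triangle of $T^1$, so the two signs in
(\ref{base}) are equal to $1$. At each of the two insertions, substitute
\[
r_a=\e_a/a,\qquad r_b=\e_b/b,\qquad r_c=-2\e_c/c,
\]
so that $N=0$. This defines a ring homomorphism
$\phi\colon\L\to\Q[A_+^{\pm1},e^{\pm1},e'^{\pm1}]$. By (\ref{forget}),
\[
\phi(h_2)=\phi(h_3)=0,\qquad \phi(h_1)=\frac{2S}{A_+ee'},\qquad\text{where } S=A_+^2+e^2+e'^2 .
\]
By (\ref{four}), $\phi(A_-)=-\phi(X)=A_+$. The element $w-z'$ belongs to $\L$ and has degree $0$,
and
\[
\phi(w-z')=\frac{k_1A_+^2+k_2e^2+k_3e'^2}{ee'}\qquad\text{with } 1\le k_1,k_2,k_3\le 2 .
\]
If $w-z'$ belonged to $\A$, Lemma~\ref{square} would give a constant $k$ such that $S^2$ divides
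\[
k_1A_+^2+k_2e^2+k_3e'^2-k\,ee'
\]
in the Laurent polynomial ring, and hence in the polynomial ring. This is impossible for a nonzero
polynomial of degree $2$.
\end{proof}

\subsection{}
We can now carry out the last step of \S\ref{config}.

\begin{theorem}\label{TH1}
Let $\Sigma$ be a closed surface of genus $g\ge1$ with $m\ge3$ punctures, and let $\tB$ be any
matrix of type $\Sigma$. Neither $\A(\tB)$ nor $\A(\tB)_\loc$ has a positive basis containing the
cluster monomials. In particular, neither of them has a monoidal categorification.
\end{theorem}

\begin{proof}
Suppose that $\B$ is such a basis. Consider the cluster variables
\[
u_1=x_{\b_{12}^{(2)}},\qquad u_2=x_{\b_{23}^{(3)}},\qquad u_3=x_{\b_{31}^{(1)}},\qquad
c^s=x_{(\g^s)^{(3)}},\qquad d^t=x_{(\eta^t)^{(1)}} .
\]
Apply (\ref{digon}) to the digon around $p_2$ bounded by $(\g^\pm)^{(3)}$, and to the digon around
$p_3$ bounded by $(\eta^\pm)^{(1)}$. We get
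\[
u_1u_2=M_+c^++M_-c^-,\qquad u_2u_3=N_+d^++N_-d^-,
\]
where $M_\pm,N_\pm$ are monomials in the frozen variables. The elements
\[
P^s=M_s\,c^su_3,\qquad R^t=N_t\,u_1d^t
\]
belong to $\N\B$, and $P^++P^-=u_1u_2u_3=R^++R^-$. Let $Q^{st}\in\N\B$ be given by
Lemma~\ref{refine}\,(ii).

Now set the frozen variables equal to $1$. By Lemma~\ref{refine}\,(i), the elements
$\overline{Q^{st}}$ of $\A$ have nonnegative Laurent expansions in the cluster $\mathbf x$ of
\S\ref{seed}. By (\ref{notch}) and (\ref{four}),
\[
\overline{P^s}=h_1h_3\,\g^s\b_{31}=h_1(\a^{s+}+\a^{s-}),\qquad
\overline{R^t}=h_1h_2\,\b_{12}\,\eta^t=h_1(\a^{+t}+\a^{-t}).
\]
Putting $z'=w-\overline{Q^{++}}$, we deduce that
\begin{align*}
\overline{Q^{++}}&=h_1A_+-z',&\overline{Q^{+-}}&=h_1X+z',\\
\overline{Q^{--}}&=h_1A_--z',&\overline{Q^{-+}}&=h_1X'+z'.
\end{align*}
A monomial with a negative coefficient in $z'$ would have to occur in both $h_1X$ and $h_1X'$.
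So $z'\ge0$ by Lemma~\ref{support}\,(i). The two equations on the left then give $z'\le z$.
Since $w-z'=\overline{Q^{++}}\in\A$, this contradicts Lemma~\ref{notin2}.
\end{proof}

\begin{remark}
(a) The proof only requires $\B$ to contain the monomials in the single cluster attached to $T$,
and $\N\B$ to contain the five further variables $u_3,c^\pm,d^\pm$.
It is also valid, without change, for bases over $\Q$ or $\R$ with nonnegative structure constants.

\smallskip
(b) Suppose that $\tB$ is part of a compatible pair, and let $\A_q$ be the corresponding quantum
cluster algebra \cite{BZ}. Then $\A_q$ has no $\Z[q^{\pm1/2}]$-basis which contains the quantum
cluster monomials and has structure constants in $\N[q^{\pm1/2}]$. Indeed, multiplying such a basis
by all the powers of $q^{1/2}$ would give a positive $\Z$-basis. The proof of Lemma~\ref{refine}
applies to it. The quantum exchange relations and the equality $(u_1u_2)u_3=u_1(u_2u_3)$ give
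elements $P^s,R^t$ as above, up to powers of $q^{1/2}$. One concludes in the same way, after setting
$q^{1/2}$ and the frozen variables equal to $1$.

\smallskip
(c) By (\ref{notch}), $w^2=A_+A_+^{(1)}$ is a product of two cluster variables. So $\A$ is not
integrally closed, and $w$ belongs to the upper cluster algebra. This is consistent with the
existence of positive bases for the larger algebras considered in \cite{GHKK,DM,MQ}.
\end{remark}

\section{Nonflatness over the ring of coefficients}

\subsection{}
Let $\tB$ be of type $\Sigma$, and let $R$ be the ring of Laurent polynomials over $\Z$ in the
frozen variables. In a given seed, put
\[
y_i=\prod_{j>n}x_j^{b_{ji}}\quad(1\le i\le n),\qquad Y_p=\prod_{i=1}^n y_i^{\deg_pi}.
\]

\begin{lemma}\label{casimir}
Let $p$ be a puncture.
\begin{itemize}
\item[\rm(i)] The monomial $Y_p$ does not depend on the seed.
\item[\rm(ii)] In the situation of {\rm(\ref{digon})}, we have
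$(1-Y_p)\,x_{\g^\pm}\in R\,x_\b\, x_{\b'^{(p)}}+R\,x_{\b^{(p)}}\,x_{\b'}$.
\item[\rm(iii)] If $Y_p=1$, there is an element $h$ of the fraction field of $\A(\tB)$ such that
$x_{\g^{(p)}}=h^{\deg_p\g}\,x_\g$ for every tagged arc $\g$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) Write $\delta_i=\deg_pi$ and mutate at $k$. By (\ref{balanced}), the sums
$\sum_{i\le n}[b_{ki}]_+\delta_i$ and $\sum_{i\le n}[-b_{ki}]_+\delta_i$ have a common value $s$,
and the new variable has degree $s-\delta_k$. For $j>n$ and $i\ne k$, the mutated matrix has entries
\[
b'_{jk}=-b_{jk},\qquad b'_{ji}=b_{ji}+[b_{jk}]_+[b_{ki}]_+-[-b_{jk}]_+[-b_{ki}]_+ .
\]
So the new exponent of $x_j$ in $Y_p$ is
\[
\sum_{i\ne k}b_{ji}\delta_i+b_{jk}s-b_{jk}(s-\delta_k)=\sum_ib_{ji}\delta_i .
\]

(ii) Use a seed containing $\g^\pm,\b,\b^{(p)}$. In it, $Y_p=y_\b/y_{\b^{(p)}}$. The columns of $B$
labeled by $\b$ and $\b^{(p)}$ are equal, so $M_+/M_-=y_\b^{\e}$ and
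$M'_+/M'_-=y_{\b^{(p)}}^{\e}$ with the same sign $\e$. The determinant of the linear system
(\ref{digon}) is therefore $1-Y_p$ times a unit of $R$, and the claim follows from Cramer's rule.

(iii) Choose a seed containing a pair $\b,\b^{(p)}$ as in \S\ref{tagged}. Since $Y_p=1$, we have
$y_\b=y_{\b^{(p)}}$, so the extended exchange matrix is invariant under the transposition of $\b$
and $\b^{(p)}$. Let $\theta$ be the field automorphism which swaps $x_\b$ and $x_{\b^{(p)}}$ and
fixes the other variables of the seed. Changing all tags at $p$ commutes with flips, and it acts on
our tagged triangulation by the same transposition. By induction on the number of flips,
$\theta(x_\g)=x_{\g^{(p)}}$ for all $\g$.

Put $h=x_{\b^{(p)}}/x_\b$. Then $\theta(x)=h^{\deg_px}x$ for every variable $x$ of the seed. The
same formula then holds for every homogeneous Laurent polynomial, in particular for $x_\g$.
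\end{proof}

\subsection{}
We attach two frozen variables $f_2,f_3$ to the seed of \S\ref{seed} by prescribing
\[
y_{\b_{12}}=f_2,\qquad y_{\b_{12}^{(2)}}=f_2^{-1},\qquad
y_{\b_{31}}=f_3,\qquad y_{\b_{31}^{(3)}}=f_3^{-1},
\]
and $y_i=1$ for all the other arcs. Let $\tB$ be the resulting $(n+2)\times n$ matrix. Then
\[
Y_{p_1}=1,\qquad Y_{p_2}=f_2^2,\qquad Y_{p_3}=f_3^2 .
\]

\begin{theorem}\label{TH2}
For this matrix $\tB$, the cluster algebra $\A(\tB)_\loc$ is not flat over
$R=\Z[f_2^{\pm1},f_3^{\pm1}]$, and $\A(\tB)$ is not flat over $\Z[f_2,f_3]$.
In particular, neither of them has a basis over its ring of coefficients.
\end{theorem}

\begin{proof}
Flatness is preserved by localization, so it suffices to treat $\A'=\A(\tB)_\loc$.
Let $h$ be given by Lemma~\ref{casimir}\,(iii) for the puncture $p_1$, and put
\[
\widetilde w=h\,x_{\a^{++}},\qquad c_2=1-f_2^2,\qquad c_3=1-f_3^2 .
\]
Lemma~\ref{casimir}\,(ii), applied to the digon around $p_2$ bounded by $\a^{++}$ and $\a^{-+}$,
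shows that
\[
c_2\,x_{\a^{++}}\in R\,x_{\b_{12}}\,x_{(\eta^+)^{(2)}}+R\,x_{\b_{12}^{(2)}}\,x_{\eta^+}.
\]
The arcs $\b_{12}$ and $\b_{12}^{(2)}$ have exactly one end at $p_1$, and it is plain. So
$h\,x_{\b_{12}}$ and $h\,x_{\b_{12}^{(2)}}$ are cluster variables, and $c_2\widetilde w\in\A'$.
The digon around $p_3$ bounded by $\a^{++}$ and $\a^{+-}$ gives in the same way
$c_3\widetilde w\in\A'$.

Suppose that $\A'$ is flat over $R$. Multiplication by $c_3$ is injective on $R/c_2R$, hence also
on $\A'/c_2\A'$. Since
\[
c_3\cdot(c_2\widetilde w)=c_2\cdot(c_3\widetilde w)\in c_2\A',
\]
we get $c_2\widetilde w\in c_2\A'$, that is, $\widetilde w\in\A'$. Now set $f_2=f_3=1$ in the
identity
\[
\widetilde w\,x_{\b_{12}}=x_{\b_{12}^{(1)}}\,x_{\a^{++}} .
\]
By (\ref{notch}), the image of $\widetilde w$ in $\A$ is $h_1\a^{++}=w$. This contradicts
Proposition~\ref{notin1}.
\end{proof}

\end{document}
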